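\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\title{The folk theorem for two-player continuous-time games with private Brownian monitoring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two-player repeated games in continuous time, in which each player sees the other's action only through a private signal perturbed by Brownian noise. The two noises are independent, and there is no public signal, communication or mediator. We prove that every payoff in the interior of the feasible and individually rational set is the payoff of an exact Nash equilibrium once the discount rate is small. The same bound on the discount rate works for all discrete-time versions of the game, however short their period. The result covers finite games played with mixed actions, as well as games with a continuum of actions and concave payoffs. In particular, Cournot duopolists with flexible production can approach the monopoly profit when they observe the price with independent errors. Discrete-time proofs make a player indifferent between all his strategies, which is impossible here. We use instead bounded statistics of the signals with exactly prescribed expectations, and a protocol in which no decision can be improved by what is learnt while it is being carried out.
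\end{abstract}

\tableofcontents

\section{Introduction}

The folk theorem states that patient players in a repeated game can sustain essentially any feasible payoff above their minmax values. Its standard forms are due to Fudenberg and Maskin \cite{FM} when actions are observed, and to Fudenberg, Levine, and Maskin \cite{FLM} when the players share a noisy public signal. We are interested here in \emph{private} monitoring, where each player has a signal of his own. The usual example is Stigler's oligopoly \cite{Stigler}, in which a firm must infer its rival's conduct from its own sales. The difficulty is that the players never agree on what has happened, so that continuation play need not be an equilibrium. We refer to Kandori \cite{Kandori} for an introduction.

In discrete time, this difficulty was overcome gradually. Compte \cite{Compte} and Kandori and Matsushima \cite{KM} allowed the players to communicate. Piccione \cite{Piccione}, Ely and V\"alim\"aki \cite{EV}, and Ely, H\"orner, and Olszewski \cite{EHO} developed belief-free equilibria, in which a player's behaviour is optimal whatever his opponent has seen. Matsushima \cite{Matsushima} combined them with the review strategies of Radner \cite{Radner} to treat the prisoner's dilemma with conditionally independent signals, and Yamamoto \cite{Yamamoto} determined which payoffs this method can reach in other games. H\"orner and Olszewski \cite{HO} proved the folk theorem for general finite games with almost perfect monitoring. Finally, Sugaya \cite{Sugaya} proved it for generic private monitoring with sufficiently large finite sets of signals.

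The situation is different when players can react quickly. Sannikov \cite{Sannikov} characterised the public equilibrium payoffs of two-player games with a public Brownian signal, and Bernard and Frei \cite{BF} obtained a folk theorem for such signals under identifiability conditions. Frequent actions can also destroy cooperation, as shown by Abreu, Milgrom, and Pearce \cite{AMP}, Fudenberg and Levine \cite{FL}, and Sannikov and Skrzypacz \cite{SS07,SS10}. The main result of \cite{SS07} is that duopolists who see a common noisy price cannot collude in public strategies as the period shrinks, however patient they are. Much less is known once information is private. Rahman \cite{Rahman14} restored collusion in that model through mediated communication. Sugaya and Wolitzky \cite{SW} bounded the incentives available under any monitoring structure of given precision. Cisternas and Kolb \cite{CK} studied linear--quadratic signalling games with private monitoring. To the best of our knowledge, whether the folk theorem holds in continuous time under private monitoring has remained open.

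One cannot answer this question by freezing actions on intervals of fixed length and quoting a discrete-time theorem. A player could then deviate for a fraction of an interval, or watch his opponent for an instant before deciding. Moreover, the constructions of \cite{HO,Sugaya} deal with unusual histories by making a player indifferent between all continuation strategies. With Brownian signals this already fails in the prisoner's dilemma, as we show in Section \ref{sec:case}.

We prove the folk theorem for two players whose signals have independent noises. The argument has three parts:
\begin{itemize}
\item[$(i)$] we reduce the problem to a game on a bounded time interval, at the end of which each player pays the other a bounded transfer of prescribed sign;
\item[$(ii)$] we build bounded statistics of a signal which make finitely many constant actions exactly optimal among all action paths;
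\item[$(iii)$] we coordinate play by an exchange of messages sent through actions, arranged so that each inference is an exact Bayes decision, taken when no further relevant information is arriving.
\end{itemize}
Part $(i)$ is the block construction of \cite{HO,Matsushima}. The general shape of a block, with an announcement followed by a path of actions enforced by a minmax threat, comes from \cite{HO}. We test a monitor by occasional deliberate deviations, an idea which we take from Rahman \cite{Rahman12}. What is new is the way in which parts $(ii)$ and $(iii)$ give exact optimality against deviations in continuous time. Our result compares with earlier ones as follows:
\begin{itemize}
\item[$(i)$] in contrast with \cite{BF,Rahman14,Sannikov}, we use neither a public signal nor a mediator;
\item[$(ii)$] in contrast with \cite{HO,Matsushima,Sugaya}, the required patience does not depend on the period length, which may be zero, and the sets of actions and signals are infinite;
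\item[$(iii)$] in contrast with \cite{Matsushima,Yamamoto}, we reach the whole individually rational set without any prisoner's dilemma structure.
\end{itemize}
The method has limits. It uses the independence of the noises in an essential way, whereas \cite{Sugaya} allows correlated signals. It is also specific to two players: with three, one listener's reply would inform another listener about the original message. We leave both extensions open.

Section \ref{sec:setting} describes the game and states the main result, Theorem \ref{thm:main}, with examples and consequences. Section \ref{sec:reduction} contains the reduction and the properties of our statistics. Section \ref{sec:construction} begins with a simple case and then proves the theorem. The statistics are constructed in Section \ref{sec:stats}.

{\footnotesize\textbf{Notations:} the letter $i\in\{1,2\}$ denotes a player (he) and $j$ his opponent (she). We identify the signs $\pm$ with $\pm1$. The Euclidean norm is $|\cdot|$, and $\Phi$ is the standard normal distribution function. The space $C^k_b$ consists of the bounded functions with bounded continuous derivatives up to order $k$.\par}

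\section{Games with private monitoring: setting and main results}\label{sec:setting}

\subsection{Probabilistic setting}

Player $i$ chooses actions in a set $A_i\subset\R^{d_i}$. His flow payoff is $g_i(a,b)$ when he plays $a\in A_i$ and his opponent plays $b\in A_j$. The following conditions are in force throughout.

\begin{assumption}\label{ass}
For each $i\in\{1,2\}$

$(i)$ the set $A_i$ is compact and convex, and has more than one point$;$

$(ii)$ the function $g_i$ is continuous, and there is $\ell>0$ such that $g_i(\cdot,b)$ is concave and $\ell$-Lipschitz for every $b\in A_j$.
\end{assumption}

We work on the canonical space of four independent objects under a probability $\P$: standard Brownian motions $Y^1$ and $Y^2$, of dimensions $d_2$ and $d_1$, and variables $U^1$ and $U^2$ uniform on $[0,1]$. The process $Y^i$ is the signal of player $i$, and $U^i$ is his private randomisation device.

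Fix a period length $\Delta\in[0,1]$. If $\Delta=0$, a \emph{strategy} of player $i$ is an $A_i$-valued process $\alpha^i$, progressively measurable for the filtration generated by $U^i$ and $Y^i$. If $\Delta>0$, we also require that $\alpha^i$ be constant on each $[k\Delta,(k+1)\Delta)$, with a value depending only on $U^i,Y^i_\Delta,\dots,Y^i_{k\Delta}$. A pair of strategies $\alpha$ defines a probability $\P^\alpha$, whose density with respect to $\P$ on the events up to time $t$ is
\begin{equation}\label{eq:density}
\prod_{i=1}^2\exp\bigg(\int_0^t\alpha^j_s\cdot\dd Y^i_s-\frac12\int_0^t|\alpha^j_s|^2\dd s\bigg).
\end{equation}
By Girsanov's theorem
\[
Y^i_t=\int_0^t\alpha^j_s\,\dd s+Z^i_t,\quad i\in\{1,2\},
\]
where $Z^1$ and $Z^2$ are independent $\P^\alpha$-Brownian motions, independent of $(U^1,U^2)$. Given a discount rate $r>0$, the payoff of player $i$ is
\[
J_i(\alpha)\coloneqq\E^{\P^\alpha}\bigg[\int_0^\infty r\e^{-rt}g_i(\alpha^i_t,\alpha^j_t)\,\dd t\bigg].
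\]

\begin{definition}
A pair of strategies is a Nash equilibrium if neither player can raise his payoff by changing his own strategy. We write $\mathcal E(r,\Delta)\subset\R^2$ for the set of equilibrium payoffs.
\end{definition}

\subsection{Main result}

The minmax values and the set of feasible and individually rational payoffs are
\[
\underline v_i\coloneqq\min_{b\in A_j}\max_{a\in A_i}g_i(a,b),\quad
V^\star\coloneqq\mathrm{conv}\big\{(g_1(a,b),g_2(b,a)):(a,b)\in A_1\times A_2\big\}\cap\{v_1\ge\underline v_1,\ v_2\ge\underline v_2\}.
\]

\begin{theorem}\label{thm:main}
For every compact subset $\mathcal K$ of the interior of $V^\star$, there is $r_0>0$ such that
\[
\mathcal K\subset\mathcal E(r,\Delta),\quad\text{for all }r\in(0,r_0]\text{ and all }\Delta\in[0,1].
\]
\end{theorem}

\paragraph{Comments on the assumptions.}
Any constant non-degenerate covariance matrix for $Z^i$ can be reduced to the identity by a linear change of the variable in $A_j$. A signal may also depend additively on the observer's own action, since he can subtract that term. Concavity ensures that a player gains nothing by oscillating rapidly, which the signal could not reveal. Finally, the measures $\P^\alpha$ are all equivalent on bounded time intervals. No deviation is ever detected with certainty, so the equilibria do not rest on threats off the equilibrium path.

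\subsection{Examples}

\paragraph{Finite games.}
Consider a finite game in which each pure action of player $i$ gives a certain drift to $Y^j$, and suppose that these drifts are affinely independent. Let $\Delta=0$, and let the players hold mixed actions at each instant, as in \cite{BF}. Mixed actions correspond to the points of the simplex $A_i$ spanned by the drifts, and $g_i$ is affine in each variable. Theorem \ref{thm:main} applies, and $\underline v_i$ is the usual mixed minmax value.

\paragraph{Cournot duopoly with flexible production.}
Two firms choose outputs $q^1,q^2\in[0,1]$, and firm $i$ earns $q^i(1-q^1-q^2)$. It observes a cumulative price with drift $1-q^1-q^2$ and volatility $\sigma>0$, the noises of the two firms being independent. Net of its own output, and after rescaling, this is a signal with drift $q^j/\sigma$ and unit volatility. Here $V^\star=\{v_1\ge0,\ v_2\ge0,\ v_1+v_2\le1/4\}$. Patient firms can therefore approach every division of the monopoly profit, uniformly in $\Delta$. When the two noises coincide, one recovers the setting of the impossibility result in \cite{SS07}.

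\subsection{Two consequences}

In both examples $g_i$ is convex in the opponent's action. The limit set is then identified exactly.

\begin{corollary}
If each $g_i(a,\cdot)$ is convex and $V^\star$ has non-empty interior, then $\mathcal E(r,\Delta)$ converges to $V^\star$ in the Hausdorff distance as $r\to0$, uniformly in $\Delta\in[0,1]$.
\end{corollary}
\begin{proof}
Every payoff is feasible. By the minimax theorem, some constant action guarantees $\underline v_i$ to player $i$. Hence $\mathcal E(r,\Delta)\subset V^\star$. Since the convex set $V^\star$ is the closure of its interior, Theorem \ref{thm:main} gives the conclusion.
\end{proof}

In continuous time, precise signals can replace patience.

\begin{corollary}
Let $\Delta=0$, fix $r>0$, and multiply both noises by $\sigma>0$. Every compact subset of the interior of $V^\star$ consists of equilibrium payoffs when $\sigma$ is small.
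\end{corollary}
\begin{proof}
The processes $\sigma^{-2}Y^i_{\sigma^2t}$ are the signals of a game with unit noise and discount rate $r\sigma^2$.
\end{proof}

\section{Reduction to a finite-horizon game with transfers}\label{sec:reduction}

\subsection{Block equilibria}

The next result is the continuous-time form of the construction in \cite{HO,Matsushima}. Player $j$ holds a private state $x\in\{+,-\}$, which determines the continuation payoff $v_i^x$ of her opponent.

\begin{proposition}\label{prop:block}
Let $T>0$, a multiple of $\Delta$ if $\Delta>0$, and let $v_i^-<v_i^+$ for $i\in\{1,2\}$. Suppose that for each $j$ and each sign $x$, there are a strategy $\alpha^{j,x}$ on $[0,T]$ and a function $\tau^{j,x}$ of the information of player $j$ at time $T$, such that

$(i)$ we always have $0\le-x\tau^{j,x}\le\e^{-rT}(v_i^+-v_i^-);$

$(ii)$ when player $j$ uses $\alpha^{j,x}$ and player $i$ uses any strategy $\alpha^i$
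\[
\E\bigg[\int_0^Tr\e^{-rt}\big(g_i(\alpha^i_t,\alpha^{j,x}_t)-v_i^x\big)\dd t+\tau^{j,x}\bigg]\le0,
\]
with equality for $\alpha^i=\alpha^{i,+}$ and for $\alpha^i=\alpha^{i,-}$.

Then $[v_1^-,v_1^+]\times[v_2^-,v_2^+]\subset\mathcal E(r,\Delta)$.
\end{proposition}

\begin{proof}
Divide time into blocks of length $T$. If her state in block $k$ is $x_k$, player $j$ applies $\alpha^{j,x_k}$ to the increments of her signal in that block, with fresh private randomisation. She then changes state with probability $\e^{rT}|\tau^{j,x_k}|/(v_i^+-v_i^-)$. By $(i)$, the conditional mean of $v_i^{x_{k+1}}-v_i^{x_k}$ at the end of the block is $\e^{rT}\tau^{j,x_k}$.

Let player $i$ use any strategy. Conditionally on the past of both players, his play in block $k$ is a strategy of the game on $[0,T]$. By $(ii)$, the bounded sequence
\[
M_k\coloneqq\int_0^{kT}r\e^{-rt}g_i(\alpha^i_t,\alpha^j_t)\,\dd t+\e^{-rkT}v_i^{x_k}
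\]
has non-increasing expectation. Its expectation is constant if player $i$ also follows the rule above. Letting $k\to\infty$, we see that this rule is a best response and yields $\E[v_i^{x_0}]$. Drawing the two initial states independently, with suitable probabilities, gives every point of the rectangle.
\end{proof}

\subsection{Statistics of a stage}

A block will consist of \emph{stages} of length $L\ge2$, where $L$ is a multiple of $\Delta$ if $\Delta>0$. On $[0,L]$, let $w(t)\coloneqq r\e^{-rt}/(1-\e^{-rL})$. If $\Delta>0$, replace $w$ by its average over each period, which does not change any payoff. Since $\e^{-rL}\le Lw\le\e^{rL}$, we can write
\[
w=\frac1L+\varsigma\omega,\quad\text{with}\quad\int_0^L\omega\,\dd t=0,\quad\int_0^L\omega^2\dd t=\frac1L,\quad0<\varsigma\le\e^{rL}-1.
\]
With time measured from the start of a stage, player $j$ computes
\[
y\coloneqq\frac1L\int_0^L\dd Y^j_t,\quad z\coloneqq\int_0^L\omega(t)\,\dd Y^j_t.
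\]
If player $i$ follows a deterministic path $a:[0,L]\to A_i$, then
\begin{equation}\label{eq:gauss}
(y,z)\text{ is Gaussian with covariance }L^{-1}\mathrm{Id}\text{ and mean }(\bar a,\tilde a)\coloneqq\bigg(\frac1L\int_0^La_t\,\dd t,\int_0^L\omega(t)a_t\,\dd t\bigg).
\end{equation}

This extends to arbitrary strategies of player $i$, provided that player $j$ chooses a constant action at the start of each stage. Indeed, let
\[
\mathcal G_l\coloneqq\sigma\big(U^1,U^2,Z^i,(Z^j_t)_{t\le(l-1)L}\big).
\]
By induction on $l$, the actions of both players during the $l$-th stage are $\mathcal G_l$-measurable. The increments of $Z^j$ in that stage are independent of $\mathcal G_l$. Hence \eqref{eq:gauss} holds for the $l$-th stage conditionally on $\mathcal G_l$. This is where the independence of the noises enters.

Put $G\coloneqq\max_i\sup|g_i|$. The following proposition is proved in Section \ref{sec:stats}. Its expectations refer to the law \eqref{eq:gauss}.

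\begin{proposition}\label{prop:stats}
Let $\delta,\gamma>0$ satisfy $6\ell\gamma+4\gamma^2\le\delta/2$. Let $F\subset A_i$ be a finite set with at least two points, such that every point of $A_i$ is within distance $\gamma$ of $F$.

$(i)$ Fix $b\in A_j$ and a sign $x$. If $L$ is large and $rL$ is small, there is a function $\rho^x_b(y,z)$, bounded by $G+\delta$, such that
\begin{equation}\label{eq:rho-mean}
\E[\rho^x_b(y,z)]\ge\int_0^Lw(t)g_i(a_t,b)\,\dd t\quad\text{for every path }a,
\end{equation}
with equality when $a$ is constant with value in $F$, and such that
\begin{equation}\label{eq:rho-path}
x\big(\rho^x_b(y,z)-g_i(f,b)\big)\ge-\delta\quad\text{whenever }f\text{ is a point of }F\text{ nearest to }y.
\end{equation}

$(ii)$ If $L$ is large, there are functions $e_f(y)$, $f\in F$, whose means $\lambda_f(\bar a)\coloneqq\E[e_f(y)]$ satisfy on $A_i$
\begin{equation}\label{eq:lambda}
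\lambda_f\ge0,\quad\sum_{f\in F}\lambda_f=1,\quad\lambda_f(f)=1.
\end{equation}
Moreover, there are numbers $\epsilon_L\to0$ such that $-\epsilon_L\le e_f\le1+\epsilon_L$, and such that $e_f(y)\le1/2+\epsilon_L$ whenever $f$ is not a point of $F$ nearest to $y$.
\end{proposition}

Charging $\rho^x_b$ to player $i$ thus makes him indifferent between the constant actions in $F$, and no other path does better. For payments that are linear in the $e_f$, any path is equivalent to a lottery on $F$.

\section{Construction of the equilibria}\label{sec:construction}

\subsection{A case study}\label{sec:case}

Take the prisoner's dilemma $A_i=[0,1]$, $g_i(a,b)=2b-a$, with $\Delta=0$. We first check that no strategy $\alpha^j$ makes player $i$ indifferent between all of his own. If he plays $\theta\1_{[0,1]}(t)$, his payoff is
\[
-(1-\e^{-r})\theta+\E^\P\big[\Xi\exp(\theta Y^j_1-\theta^2/2)\big],\quad\text{where}\quad\Xi\coloneqq2\int_0^\infty r\e^{-rt}\alpha^j_t\,\dd t\in[0,2].
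\]
The second term is a bounded real-analytic function of $\theta\in\R$. It cannot agree on $[0,1]$ with a non-constant affine function, so the payoff is not constant.

Indifference between finitely many paths is enough here. Fix $\delta<1/2$ and a set $F$ as in Proposition \ref{prop:stats} containing $0$ and $1$. Let $T=L$, $v_i^-=\delta$ and $v_i^+=1-\delta$. Player $j$ plays $b=1$ in state $+$ and $b=0$ in state $-$, and we put
\[
\tau^{j,x}\coloneqq(1-\e^{-rL})\big(v_i^x-\rho^x_b(y,z)\big).
\]
For small $r$, the two conditions of Proposition \ref{prop:block} follow from \eqref{eq:rho-path} and \eqref{eq:rho-mean}. Hence $[\delta,1-\delta]^2\subset\mathcal E(r,0)$. This is Matsushima's argument \cite{Matsushima}. It works because each player can fix the level of the other's payoff alone. In a general game, the players must learn each other's states and must react to deviations within a block.

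\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection{Step 1: the strategies}

Fix $v$ and $\delta>0$ with $v+[-5\delta,5\delta]^2\subset V^\star$. In particular $|v_i|+5\delta\le G$. We shall apply Proposition \ref{prop:block} with $v_i^x\coloneqq v_i+\delta x$, for all small $r$ and all $\Delta$. This suffices, since $\mathcal K$ is covered by finitely many squares $v+[-\delta,\delta]^2$ of this kind.

For each pair of signs $(x_1,x_2)$, the point $(v_1+5\delta x_2,v_2+5\delta x_1)$ is feasible. It is therefore the limit of the average payoffs along some sequence of action pairs, which we index by $l\ge3$. Write $a^i_l(x_i,x_j)$ for the action of player $i$ in that sequence, with his own sign first. Choose $n\ge12G/\delta$ so large that, for all $i$ and all signs
\begin{equation}\label{eq:paths}
\bigg|\sum_{l=3}^{l'}\Big(g_i\big(a^i_l(x_i,x_j),a^j_l(x_j,x_i)\big)-v_i-5\delta x_j\Big)\bigg|\le\frac{\delta n}2,\quad 2\le l'\le n.
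\end{equation}
Let $\underline a^j\in A_j$ attain the minimum defining $\underline v_i$, so that $g_i(\cdot,\underline a^j)\le v_i-5\delta$. Let $s^i_+,s^i_-$ be two points of $A_i$ at maximal distance, and set
\[
\vartheta_i(y)\coloneqq\frac{(2y-s^i_+-s^i_-)\cdot(s^i_+-s^i_-)}{|s^i_+-s^i_-|^2},\quad h_i\coloneqq\frac2{|s^i_+-s^i_-|\sqrt L}.
\]
Then $\vartheta_i(s^i_\pm)=\pm1$ and $\vartheta_i(A_i)=[-1,1]$. Choose a set $F_i$ as in Proposition \ref{prop:stats} which contains $s^i_\pm$, $\underline a^i$ and all the $a^i_l(\cdot,\cdot)$ with $l\le n$. Finally, put
\[
\varepsilon\coloneqq\frac{\delta}{16G},\quad\eta\coloneqq\frac\varepsilon{2n}.
\]
All these objects except $h_i$ are now fixed. We shall take $L$ large, and then $r$ small. The notation $o(1)$ refers to $L\to\infty$, and is uniform in $r$, $\Delta$ and the signals.

A block has $n$ stages, so $T=nL$. Let $(y^j_l,z^j_l)$ be the statistics of player $j$ in stage $l$, and let $u^j_l\coloneqq\vartheta_i(y^j_l)$. At the start of the block, she privately makes the following independent draws.
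\begin{itemize}
\item A \emph{message} $m^j$. In state $-$, it is $-$. In state $+$, it is $+$ with probability $p(+)\coloneqq1-\eta$, and $-$ with probability $p(-)\coloneqq\eta$.
\item \emph{Test actions} $t^j_3,\dots,t^j_n$. The action $t^j_l$ equals $a^j_l(+,-)$ with probability $1-\eta$. Otherwise it is uniform on the rest of $F_j$, and we say that there is a \emph{test} at stage $l$.
\end{itemize}
In stage $1$ she plays $s^j_{m^j}$. She then sets $\mu^j\coloneqq+$ if $u^j_1\ge0$, and $\mu^j\coloneqq-$ otherwise. This is her reading of the opponent's message. In stage $2$ she acknowledges it by playing $s^j_{\mu^j}$. In stage $l\ge3$ she plays
\[
\begin{cases}
a^j_l(+,+),&\text{if }(m^j,\mu^j)=(+,+),\\
t^j_l,&\text{if }(m^j,\mu^j)=(+,-),\\
a^j_l(-,\mu^j),&\text{if }m^j=-\text{ and }\Gamma^j_l(\mu^j)<2,\\
\underline a^j,&\text{if }m^j=-\text{ and }\Gamma^j_l(\mu^j)\ge2,
\end{cases}
\]
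where
\begin{equation}\label{eq:Gamma}
\Gamma^j_l(\mu)\coloneqq\prod_{k=3}^{l-1}\ \sum_{f\in F_i}\exp\bigg(\frac L2\Big(|y^j_k-a^i_k(\mu,-)|^2-|y^j_k-f|^2\Big)\bigg).
\end{equation}
This defines $\alpha^{j,+}$ and $\alpha^{j,-}$. Each factor in \eqref{eq:Gamma} is at least $1$. It is at least $2$ if $a^i_k(\mu,-)$ is not a point of $F_i$ nearest to $y^j_k$.

\subsubsection{Step 2: the transfers}

We now fix $j$ and drop the superscript from her variables $y_l,z_l,u_l,m,t_l$. Let $b_l\in F_j$ be her action in stage $l$, and let $\beta\coloneqq\e^{-rL}$. We use Proposition \ref{prop:stats} with $F=F_i$ and with each $b\in F_j$, and define
\begin{equation}\label{eq:tau}
D^x\coloneqq\sum_{l=1}^n\beta^{l-1}\big(v_i^x-\rho^x_{b_l}(y_l,z_l)\big),\quad
\tau^{j,-}\coloneqq(1-\beta)D^-,\quad
\tau^{j,+}\coloneqq(1-\beta)\big(D^+-8Gn(\Pi-\pi)\big).
\end{equation}
The constant $\pi$ is given by Lemma \ref{lem:penalty} below. The random variable $\Pi$ is a penalty, whose purpose is to keep $\tau^{j,+}$ non-positive. Its definition needs two ingredients.

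The first is a function which switches penalties off exactly after the action $s^i_-$. Let $\zeta$ be standard normal, and put
\[
\kappa(u)\coloneqq\1_{\{u\ge1/2\}}-c_L\1_{\{0<u<1/2\}},\quad
c_L\coloneqq\frac{\P[-1+h_i\zeta\ge1/2]}{\P[0<-1+h_i\zeta<1/2]},\quad
K(\theta)\coloneqq\E[\kappa(\theta+h_i\zeta)].
\]
Then $c_L=o(1)$, and
\begin{equation}\label{eq:K}
K(-1)=0,\quad K(\theta)\ge0\ \text{ for }\theta\ge-1.
\end{equation}
The equality is the definition of $c_L$. For the inequality, let $q$ be the density of $\theta+h_i\zeta$ relative to the law of $-1+h_i\zeta$. It is non-decreasing, so $\kappa\cdot(q-q(1/2))\ge0$. The mean of this function under the latter law is $K(\theta)$.

The second ingredient scores the actions of player $i$ in the stages $l\ge3$. Let $p_l$ be the probability of the realised sequence $(t_3,\dots,t_{l-1})$, with $p_3=1$. Let $f_l\coloneqq a^i_l(-,+)$ if there is no test before stage $l$, and $f_l\coloneqq\underline a^i$ otherwise. Put
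\[
\Sigma^+\coloneqq\sum_{l=3}^n\big(1-e_{a^i_l(+,+)}(y_l)\big),\quad
\Sigma^-\coloneqq\sum_{l=3}^n\bigg(\frac{1-e_{f_l}(y_l)}{p_l}-\nu_l\bigg).
\]
The constants $\nu_l$ are defined as follows. If $a^i_l(-,+)=\underline a^i$, then $\nu_l\coloneqq0$. Otherwise $\nu_l$ is the mean of $\min\{1,\Gamma^i_l(+)-1\}$ when the $y^i_k$ are independent Gaussian vectors with means $a^j_k(+,-)$ and covariance $L^{-1}\mathrm{Id}$. Under this law $\Gamma^i_l(+)\to1$ in probability, so $\nu_l=o(1)$.

The penalty is $\Pi\coloneqq\Pi_0+\Pi_1+\Pi_2+\Pi_3$, where
\begin{align*}
\Pi_0&\coloneqq\1_{\{m=-,\text{ or there is a test at some stage}\}},&
\Pi_1&\coloneqq\1_{\{|u_1|<1/2\}}+\1_{\{|u_2|<1/2\}},\\
\Pi_2&\coloneqq\frac{\1_{\{mu_2<0\}}}{p(m)},&
\Pi_3&\coloneqq\1_{\{m=+\}}\kappa(u_2)\sum_{\mu\in\{+,-\}}\kappa(\mu u_1)\Sigma^\mu.
\end{align*}
Player $i$ has no influence on $\Pi_0$. The term $\Pi_1$ penalises ambiguous messages, and $\Pi_2$ a wrong acknowledgement. The term $\Pi_3$ penalises play that is inconsistent with his first two stages. It does not penalise him, on average, for keeping to his plan when he later suspects a misunderstanding.

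\subsubsection{Step 3: incentives}

\begin{lemma}\label{lem:penalty}
There is a constant $\pi\in[0,n\eta+o(1)]$ such that, when player $j$ uses $\alpha^{j,+}$, every strategy of player $i$ gives $\E[\Pi]\ge\pi$. Equality holds for $\alpha^{i,+}$ and $\alpha^{i,-}$.
\end{lemma}

\begin{proof}
Fix a strategy of player $i$. Let $\bar a_l\in A_i$ be his average action in stage $l$, and $\theta_l\coloneqq\vartheta_i(\bar a_l)\in[-1,1]$. Given $\mathcal G_l$, the variable $u_l$ is normal with mean $\theta_l$ and variance $h_i^2$. We show that both prescribed strategies minimise each of the four expectations. The first is immediate, since $\E[\Pi_0]\le n\eta$ does not depend on the strategy.

\emph{The term $\Pi_1$.} The probability that $|\theta+h_i\zeta|<1/2$ is even in $\theta$ and decreasing in $|\theta|$. On $[-1,1]$ it is minimal at $\theta=\pm1$, where it is $o(1)$. The prescribed strategies have $\theta_1,\theta_2\in\{-1,1\}$.

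\emph{The term $\Pi_2$.} Let $\P_\pm$ be the conditional probabilities given $m=\pm$. Up to time $2L$, the message affects the strategy of player $j$ only through her action in stage $1$. By \eqref{eq:density}, the law of $(U^i,Y^1,Y^2)$ on $[0,2L]$ under $\P_-$ therefore has density
\[
\varrho\coloneqq\exp\bigg(\frac L2\Big(|y^i_1-s^j_+|^2-|y^i_1-s^j_-|^2\Big)\bigg)
\]
with respect to its law under $\P_+$. Since $\varrho$ is $\mathcal G_2$-measurable
\[
\E[\Pi_2]=\P_+[u_2<0]+\P_-[u_2>0]=\E^{\P_+}\big[1+(\varrho-1)\Phi(\theta_2/h_i)\big].
\]
The integrand is minimised by taking $\theta_2=1$ on $\{\varrho<1\}=\{u^i_1>0\}$, and $\theta_2=-1$ on $\{\varrho>1\}$. This is the prescribed acknowledgement. The minimum does not depend on anything else that player $i$ does, because the law of $\varrho$ under $\P_+$ does not. It is at most $2\Phi(-1/h_1)+2\Phi(-1/h_2)=o(1)$, since a wrong sign of $u_2$ then requires one of the two transmissions to fail.

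\emph{The term $\Pi_3$.} We claim that $\E[\Pi_3]\ge0$, with equality for the prescribed strategies. For a sign $\mu$, let $\Q^\mu$ be the probability obtained when player $i$ keeps his strategy, while player $j$ ignores her signal and plays as if $(m,\mu^j)=(+,\mu)$. If $m=+$ and $\kappa(\mu u_1)\ne0$, this is what she actually does, so the densities \eqref{eq:density} coincide on that event. Hence
\[
\E[\Pi_3]=(1-\eta)\sum_\mu\E^{\Q^\mu}\big[\kappa(\mu u_1)\kappa(u_2)\Sigma^\mu\big].
\]
Under $\Q^\mu$, all actions are functions of $(U^1,U^2,Z^i)$. Given these variables, $y_1,\dots,y_n$ are independent, with the laws \eqref{eq:gauss}. Therefore
\[
\E[\Pi_3]=(1-\eta)\sum_\mu\E^{\Q^\mu}\big[W^\mu\bar\Sigma^\mu\big],\quad W^\mu\coloneqq K(\mu\theta_1)K(\theta_2),
\]
where $\bar\Sigma^\mu$ is $\Sigma^\mu$ with each $e_f(y_l)$ replaced by $\lambda_f(\bar a_l)$. By \eqref{eq:K} we have $W^\mu\ge0$. For a prescribed strategy, $W^\mu$ vanishes unless $(m^i,\mu^i)=(\mu,+)$.

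For $\mu=+$, \eqref{eq:lambda} gives $\bar\Sigma^+\ge0$. Equality holds if player $i$ plays $a^i_l(+,+)$ in every stage $l\ge3$, as is prescribed when $(m^i,\mu^i)=(+,+)$.

For $\mu=-$, fix $l\ge3$, and write $a\coloneqq a^i_l(-,+)$ and $\Gamma\coloneqq\Gamma^i_l(+)$. Let $\Q_l$ be $\Q^-$ conditioned on there being no test before stage $l$. The test actions are independent. So, given any value of $(t_3,\dots,t_{l-1})$, the law of the information of player $i$ at the end of stage $l$ has density
\[
\prod_{k=3}^{l-1}\exp\bigg(\frac L2\Big(|y^i_k-a^j_k(+,-)|^2-|y^i_k-t_k|^2\Big)\bigg)
\]
with respect to its law under $\Q_l$. These densities add up to $\Gamma$, and the sequence without tests contributes $1$. The weight $1/p_l$ cancels the probability of each sequence, and we obtain
\[
\E^{\Q^-}\bigg[W^-\frac{1-\lambda_{f_l}(\bar a_l)}{p_l}\bigg]
=\E^{\Q_l}\Big[W^-\Big\{1-\lambda_a(\bar a_l)+(\Gamma-1)\big(1-\lambda_{\underline a^i}(\bar a_l)\big)\Big\}\Big].
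\]
Suppose that $a\ne\underline a^i$. By \eqref{eq:lambda}, the numbers $1-\lambda_a(\bar a_l)$ and $1-\lambda_{\underline a^i}(\bar a_l)$ are non-negative, with sum at least $1$. The expression in braces is thus at least $\min\{1,\Gamma-1\}$. Equality holds if player $i$ plays $a$ when $\Gamma<2$ and $\underline a^i$ when $\Gamma\ge2$, as is prescribed when $(m^i,\mu^i)=(-,+)$. If $a=\underline a^i$, the expression is non-negative, and vanishes for the prescribed action.

Under $\Q_l$, the variable $\Gamma$ depends only on the increments of $Z^i$ after time $2L$. It is therefore independent of $W^-$, which has the same law as under $\Q^-$. In both cases, the last display is at least $\nu_l\E^{\Q^-}[W^-]$, with equality for the prescribed strategies. Summing over $l$ proves the claim.

It remains to take for $\pi$ the sum of the four minima.
\end{proof}

We can now verify condition $(ii)$ of Proposition \ref{prop:block}. By the definitions of $w$ and $D^x$
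\[
\int_0^Tr\e^{-rt}\big(g_i(\alpha^i_t,\alpha^{j,x}_t)-v_i^x\big)\dd t+(1-\beta)D^x
=(1-\beta)\sum_{l=1}^n\beta^{l-1}\bigg(\int_0^Lw(t)g_i\big(\alpha^i_{(l-1)L+t},b_l\big)\dd t-\rho^x_{b_l}(y_l,z_l)\bigg).
\]
By \eqref{eq:rho-mean}, the $l$-th term has non-positive conditional mean given $\mathcal G_l$. This mean is zero for $\alpha^{i,\pm}$, which play a constant action from $F_i$ in each stage. This settles the case $x=-$. For $x=+$, we combine it with Lemma \ref{lem:penalty}.

\subsubsection{Step 4: the sign of the transfers}

The bounds in this step hold for every realisation of the signals and draws. Each $v_i^x-\rho^x_{b_l}$ is bounded by $2G$, so $|D^x|\le2Gn$. We take $r$ so small that $2G(1-\beta^n)\le\delta$. Removing the factors $\beta^{l-1}$ from $D^x$ then changes it by at most $\delta n$.

Suppose that for some points $\hat f_l\in F_i$ nearest to $y_l$, we have
\begin{equation}\label{eq:good}
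x\sum_{l=1}^n\big(g_i(\hat f_l,b_l)-v_i-5\delta x\big)\ge-\delta n.
\end{equation}
Then \eqref{eq:rho-path} gives $x\sum_l(\rho^x_{b_l}(y_l,z_l)-v_i^x)\ge2\delta n$, and hence
\begin{equation}\label{eq:D}
xD^x\le-\delta n.
\end{equation}

\emph{The state $x=-$.} Here $m=-$. Let $l^\star\le n$ be the last stage $l\ge3$ with $\Gamma^j_l(\mu^j)<2$. For $3\le l<l^\star$, we have $b_l=a^j_l(-,\mu^j)$, and we may take $\hat f_l=a^i_l(\mu^j,-)$. By \eqref{eq:paths}, these stages contribute at least $-\delta n/2$ to the left side of \eqref{eq:good}. For $l>l^\star$ we have $b_l=\underline a^j$, and the contribution is non-negative. Stages $1$, $2$ and $l^\star$ contribute at least $-6G\ge-\delta n/2$. So \eqref{eq:good} holds, and $\tau^{j,-}\ge0$.

\emph{The state $x=+$.} The weights $1/p_l$ are at least $1$, and bounded independently of $L$. By Proposition \ref{prop:stats}$(ii)$, the sums $\Sigma^\pm$ are thus bounded independently of $L$, and $\Sigma^\pm\ge-o(1)$. Since $\kappa$ takes only the values $0$, $1$ and $-c_L$, we get $\Pi_3\ge-o(1)$. For large $L$, we therefore have $\Pi\ge-\varepsilon$. We also have $\pi\le\varepsilon$, by Lemma \ref{lem:penalty} and the choice of $\eta$. There are three cases.
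\begin{itemize}
\item[$(a)$] If $\Pi_0+\Pi_1+\Pi_2\ne0$, this sum is at least $1$, so $\Pi\ge1-o(1)$.
\end{itemize}
Outside case $(a)$, we have $m=+$, there is no test, $|u_1|\ge1/2$ and $u_2\ge1/2$. Then $\Pi=\Sigma^{\mu^j}$, and $b_l=a^j_l(+,\mu^j)$ for $l\ge3$.
\begin{itemize}
\item[$(b)$] If for some $l\ge3$ the action $a^i_l(\mu^j,+)$ is not a point of $F_i$ nearest to $y_l$, then $\Pi\ge1/2-o(1)$ by Proposition \ref{prop:stats}$(ii)$.
\item[$(c)$] Otherwise we may take $\hat f_l=a^i_l(\mu^j,+)$ for all $l\ge3$. Then \eqref{eq:good} follows from \eqref{eq:paths} and $4G\le\delta n/2$.
\end{itemize}
In cases $(a)$ and $(b)$, we have $\Pi-\pi\ge1/4$ for large $L$, so $8Gn(\Pi-\pi)\ge2Gn\ge D^+$. In case $(c)$, \eqref{eq:D} gives $D^+\le-\delta n$, while $8Gn(\Pi-\pi)\ge-16Gn\varepsilon=-\delta n$. Thus $\tau^{j,+}\le0$ in all cases.

To conclude, note that every requirement on $L$ holds, for both players, when $L\ge L_0$, with $L_0\ge2$ independent of $r$ and $\Delta$. Take $L\in[L_0,L_0+1]$, a multiple of $\Delta$ if $\Delta>0$. By \eqref{eq:tau}, we have $|\tau^{j,x}|\le Cr$, where $C$ is independent of $r$ and $\Delta$. Hence there is $r_0>0$, independent of $\Delta$, such that for $r\le r_0$ the smallness conditions on $rL$ are met and $|\tau^{j,x}|\le2\delta\e^{-rT}$. Condition $(i)$ of Proposition \ref{prop:block} holds, and the theorem is proved.\qed

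\section{Bounded statistics with prescribed expectations}\label{sec:stats}

\subsection{An interpolation lemma}

For a bounded function $R$ on $\R^d$, write $S_LR(c)\coloneqq\E[R(c+L^{-1/2}\zeta)]$, where $\zeta$ is a standard Gaussian vector. This smoothing cannot be inverted within bounded functions. It can, however, be inverted to first order at finitely many points.

\begin{lemma}\label{lem:interp}
Let $H\subset\R^d$ be finite and non-empty. For large $L$ there are linear maps $R\mapsto R_L$ of $C^3_b(\R^d)$ into itself, which fix the constants, such that for every $R$, as $L\to\infty$
\[
\sup|R_L-R|=o(1),\quad\text{and}\quad|S_LR_L(c)-R(c)|\le o(1)\dist(c,H)^2\ \text{ uniformly in }c\in\R^d.
\]
\end{lemma}

\begin{proof}
Let $\mathcal J\varphi\coloneqq(\varphi(c),\nabla\varphi(c))_{c\in H}$. Choose a finite-dimensional space $\mathcal V$ of smooth, compactly supported functions which $\mathcal J$ maps bijectively onto $(\R\times\R^d)^H$. For every $\varphi\in C^3_b$, we have $S_L\varphi\to\varphi$ in $C^2_b$. So for large $L$, the restriction of $\mathcal JS_L$ to $\mathcal V$ is invertible, with uniformly bounded inverse. Put
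\[
R_L\coloneqq R+(\mathcal JS_L|_{\mathcal V})^{-1}\mathcal J(R-S_LR).
\]
The correction is linear in $R$, vanishes for constant $R$, and tends to zero in $\mathcal V$. Hence $S_LR_L-R\to0$ in $C^2_b$. By construction, this difference and its gradient vanish on $H$. Taylor's formula at a point of $H$ nearest to $c$ gives the second estimate.
\end{proof}

\subsection{Proof of Proposition \ref{prop:stats}}

\emph{Step 1: proof of $(i)$.} Write $g\coloneqq g_i(\cdot,b)$. It extends to a concave $\ell$-Lipschitz function on $\R^{d_i}$. So for each $f\in F$ there is $\xi_f$, with $|\xi_f|\le\ell$, such that $g(a)\le g(f)+\xi_f\cdot(a-f)$ on $A_i$. Integrating against $w$, we get for every path $a$ and every $f\in F$
\begin{equation}\label{eq:super}
\int_0^Lw(t)g(a_t)\,\dd t\le g(f)+\xi_f\cdot(\bar a+\varsigma\tilde a-f).
\end{equation}
By the Cauchy--Schwarz inequality, $\tilde a$ lies in the closed ball $B$ of radius $\max_{A_i}|a|$ about the origin.

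Let $O\supset A_i$ be the union of the open balls of radius $2\gamma$ centred at the points of $F$. Take a smooth partition of unity $(\phi_f)_{f\in F}$ on $O$, subordinate to the open sets $\{|y-f|<2\gamma\}\setminus(F\setminus\{f\})$. Then $\phi_f(f)=1$. Take a smooth function $\chi$ with values in $[0,1]$, compactly supported in $O\times\R^{d_i}$, and equal to $1$ on $A_i\times B$. Choose $c_0\in(0,1]$ with $c_0|z|^2\le\delta/4$ on the support of $\chi$. Define
\begin{gather*}
Q(y,z)\coloneqq\sum_{f\in F}\phi_f(y)\big(g(f)+\xi_f\cdot(y-f)+|y-f|^2\big)+c_0|z|^2,\\
R^0\coloneqq\chi Q+(1-\chi)xG,\quad R^1(y,z)\coloneqq\chi(y,z)\sum_{f\in F}\phi_f(y)\,\xi_f\cdot z.
\end{gather*}
The functions $R^0$ and $R^1$ belong to $C^3_b$ and do not depend on $L$, $r$ or $\Delta$. We apply Lemma \ref{lem:interp} with $H\coloneqq F\times\{0\}$, and set $\rho^x_b\coloneqq R^0_L+\varsigma R^1_L$.

By \eqref{eq:super}
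\[
(R^0+\varsigma R^1)(\bar a,\tilde a)\ge\int_0^Lw(t)g(a_t)\,\dd t+c_0\dist\big((\bar a,\tilde a),H\big)^2.
\]
For $\varsigma\le1$, the mean of $\rho^x_b$ differs from the left side by at most $o(1)\dist((\bar a,\tilde a),H)^2$. This proves \eqref{eq:rho-mean} for large $L$. If $a\equiv f\in F$, then $(\bar a,\tilde a)=(f,0)\in H$, and the mean is exactly $g(f)$.

Next, let $\hat f$ be a point of $F$ nearest to $y$. If $y\in O$ and $\phi_f(y)>0$, then $|y-f|<2\gamma$ and $|f-\hat f|<4\gamma$. So on the support of $\chi$
\[
|Q(y,z)-g(\hat f)|\le6\ell\gamma+4\gamma^2+\delta/4\le3\delta/4.
\]
It follows that $x(R^0-g(\hat f))\ge-3\delta/4$ and $|R^0|\le G+3\delta/4$ everywhere. When $L$ is large and $rL$ is small, we have $|\rho^x_b-R^0|\le\delta/4$. This gives \eqref{eq:rho-path} and the bound $G+\delta$.

\emph{Step 2: proof of $(ii)$.} We start from Shepard's interpolation weights \cite{Shepard}
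\[
\psi_f(y)\coloneqq\frac{P_f(y)}{\sum_{f'\in F}P_{f'}(y)},\quad P_f(y)\coloneqq\prod_{f'\in F\setminus\{f\}}|y-f'|^2.
\]
The denominator is positive and of exact order $|y|^{2|F|-2}$ at infinity, so $\psi_f\in C^3_b$. These functions are non-negative, add up to $1$, and satisfy $\psi_f(f)=1$. The polynomial $P_f$ vanishes only on $F\setminus\{f\}$, and exactly to second order. Hence $\psi_f\ge c_1\dist(\cdot,F)^2$ on $A_i$, for some $c_1>0$. If $f'$ is nearer to $y$ than $f$ is, then $\psi_{f'}(y)\ge\psi_f(y)$, so $\psi_f(y)\le1/2$.

Apply Lemma \ref{lem:interp} with $H\coloneqq F$, and set $e_f\coloneqq(\psi_f)_L$. Then $|\lambda_f-\psi_f|\le o(1)\dist(\cdot,F)^2$. This gives $\lambda_f(f)=1$, and $\lambda_f\ge0$ on $A_i$ for large $L$. The map $R\mapsto R_L$ is linear and fixes the constants, so $\sum_fe_f=1$ and $\sum_f\lambda_f=1$. The pointwise bounds hold with $\epsilon_L\coloneqq\max_f\sup|e_f-\psi_f|$.\qed

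\end{document}
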